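\documentclass[a4paper,12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\def\CC{{\mathbb C}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\cB{{\mathcal B}}
\def\cC{{\mathcal C}}
\def\cE{{\mathcal E}}
\def\cG{{\mathcal G}}
\def\cM{{\mathcal M}}
\def\cP{{\mathcal P}}
\def\cR{{\mathcal R}}
\def\cS{{\mathcal S}}
\def\cU{{\mathcal U}}
\def\vm{{\mathbf m}}
\def\vu{{\mathbf u}}
\def\vx{{\mathbf x}}
\def\e{\mathrm{e}}
\def\Sph{\mathrm{S}^{n-1}}
\def\trans{\,{}^\mathrm{t}\!}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\title[Higher correlations for flat tori]{Higher correlations and gap statistics for the spectra of generic flat tori}
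\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{MSC (2020): 11P21, 11H55, 81Q50}

\begin{document}

\begin{abstract}
The Berry--Tabor conjecture predicts that the Laplace eigenvalues of a generic flat torus have Poissonian correlations of every order $k$. VanderKam proved this for almost every $n$-dimensional torus when $k\leq n/2$. We raise the range to $k\leq n-1$ in every dimension $n\geq 3$, and to $k\leq n(n-1)/4$ for large $n$. The second range goes far beyond the order, linear in $n$, at which the average of the correlation function over tori diverges. In every dimension $n\geq 3$ we also show that the gap distribution of almost every torus is exponential, up to a Taylor remainder of order about $n^2/4$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{secIntro}

Let $n\geq 3$, let $\cS$ be the space of real symmetric $n\times n$ matrices, of dimension $d=n(n+1)/2$, and let $\cP\subset\cS$ be the cone of positive definite matrices, equipped with Lebesgue measure $dQ$. We identify $Q\in\cS$ with the quadratic form $Q(x)=xQ\trans x$ on row vectors. The Laplace eigenvalues of a flat $n$-dimensional torus are the numbers $Q(m)$, $m\in\ZZ^n$, for some $Q\in\cP$, and every $Q\in\cP$ arises in this way. Set
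\begin{equation}
\zeta_Q(x)=Q(x)^{n/2},\qquad \rho=\rho(Q)=\tfrac12\vol\{x\in\RR^n: Q(x)\leq 1\}.
\end{equation}
Let $\zeta_1\leq\zeta_2\leq\cdots$ be the values of $\zeta_Q$ on $\ZZ^n\setminus\{0\}$, where each pair $\pm m$ is counted once. Weyl's law states that $\#\{j:\zeta_j\leq X\}\sim\rho X$, so the unfolded eigenvalues $\xi_j=\rho\zeta_j$ have mean spacing one.

For $k\geq2$ and $f\in C_c(\RR^{k-1})$, define the $k$-point correlation function
\begin{equation}
\cR_k(f,X)=\frac1X\sum_{\substack{j_1,\ldots,j_k\text{ distinct}\\ \xi_{j_1}\leq X}} f(\xi_{j_2}-\xi_{j_1},\ldots,\xi_{j_k}-\xi_{j_1}).
\end{equation}
The $k$-point correlation is called \emph{Poissonian} if
\begin{equation}\label{poisson}
\lim_{X\to\infty}\cR_k(f,X)=\int_{\RR^{k-1}}f(y)\,dy\qquad\text{for all } f\in C_c(\RR^{k-1}).
\end{equation}
The conjecture of Berry and Tabor \cite{BT} predicts \eqref{poisson} for generic $Q$ and all $k$. VanderKam \cite{VK2} proved it for almost every $Q$ when $k\leq n/2$. To our knowledge this has remained the best range for higher correlations; cf.\ the account in \cite[Section 1.1]{KMW}.

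Our main result replaces this linear range by a quadratic one. Put
\begin{equation}\label{Kdef}
K=\Big\lfloor\frac{d-n+1}{2}\Big\rfloor=\Big\lfloor\frac{n(n-1)+2}{4}\Big\rfloor ,
\end{equation}
and note that $K\geq n-1$.

\begin{thm}\label{thm1}
There is an absolute constant $n_0$ such that the following holds for every $n\geq3$ and almost every $Q\in\cP$.
\begin{enumerate}[{\rm (i)}]
\item The $k$-point correlation is Poissonian for $2\leq k\leq n-1$.
\item If $n\geq n_0$, the $k$-point correlation is Poissonian for $2\leq k\leq K$.
\end{enumerate}
\end{thm}

\begin{remark}
We do not prove the full conjecture: orders $k>K$ remain open in every dimension. The proof moves $2k$ eigenvalues independently by varying $Q$. This is only possible if $2k\leq d$, and \eqref{Kdef} attains that limit to leading order. The constant $n_0$ is effective but large, and we have not tried to optimise it. Part (i) includes the triple correlation in dimensions four and five.
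\end{remark}

\begin{remark}\label{remdiv}
Part (ii) cannot be obtained by computing the mean and variance of $\cR_k(f,X)$. For $n\geq 5$ and $k\geq 16n/3$, the mean over any non-empty open set of forms diverges; see Section \ref{secDiv}.
\end{remark}

For the gap distribution, the quadratic order is available in all dimensions.

\begin{thm}\label{thm2}
Let $n\geq3$. For almost every $Q\in\cP$ and all $\lambda>0$,
\begin{equation}\label{gaps}
\limsup_{X\to\infty}\bigg|\frac{\#\{j:\xi_j\leq X,\ \xi_{j+1}-\xi_j>\lambda\}}{X}-\e^{-\lambda}\bigg|\leq\frac{\lambda^{K-1}}{(K-1)!}.
\end{equation}
\end{thm}

\begin{remark}
For $n=10$ and $\lambda\leq3$, the right hand side of \eqref{gaps} is less than $10^{-10}$. For any $n$ and $\lambda=(K-1)/4$, it is at most $(\e/4)^{K-1}<\e^{-\lambda}$. Hence, on almost every torus, a positive proportion of the gaps exceed $(K-1)/4\sim n^2/16$ mean spacings.
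\end{remark}

The metric theory of these correlations began with Sarnak's theorem on the pair correlation of two-dimensional tori \cite{Sarnak}, which VanderKam extended in \cite{VK1,VK2}. Aistleitner, Blomer and Radziwi\l\l\ \cite{ABR} evaluated the triple correlation in dimension two on average, and found gaps longer than twice the mean spacing. Blomer and Li \cite{BL} treated random diagonal forms. Under explicit Diophantine conditions, the pair correlation is known in dimension two by Eskin, Margulis and Mozes \cite{EMM}, and for three-dimensional boxes by Kim, Marklof and Welsh \cite{KMW}. Poisson limits for random lattices as $n\to\infty$ appear in \cite{Klartag,Sodergren}; in the present paper the dimension is fixed. Bounds of the type \eqref{gaps} were obtained for monomial sequences modulo one in \cite{LRT}.

Our starting point, as in \cite{Sarnak,VK2}, is that $Q(m)$ is linear in $Q$. Lattice points therefore enter a thin shell independently, provided the associated rank-one matrices are far from linearly dependent. We make this precise in Sections \ref{secShells} and \ref{secGood}. Instead of counting all nearly dependent tuples, which cause the divergence in Remark \ref{remdiv}, we stop at the first point which creates a near dependence and only estimate the probability that this happens. In Section \ref{secTrunc} this gives Poisson correlations up to order $K$, once overcrowded shells are discarded.

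In Section \ref{secClusters} we describe the large clusters in high dimension, outside a set of forms small enough for the Borel--Cantelli lemma to apply to all shells at once. Here we borrow from random matrix theory the distinction between compressible and incompressible vectors \cite{RV}. The two theorems are deduced in Section \ref{secProofs}.

\section{Lattice points in thin shells}\label{secShells}

Fix a compact set $\cC\subset\cP$ and a number $W\geq1$. Let $T$ be large and put $R=T^{1/n}$. Implied constants may depend on $n$, $\cC$, $W$ and fixed test functions. The letter $c$ denotes positive exponents which depend only on $n$. For $Q\in\cC$ and $t\in[T,2T]$, set
\begin{equation}
\Lambda_t=\Lambda_t(Q)=\{m\in\ZZ^n:|\zeta_Q(m)-t|\leq W\},\qquad N_t=\#\Lambda_t .
\end{equation}
Choose a constant $C_0$ such that
\begin{equation}
\cM=\{m\in\ZZ^n: C_0^{-1}R\leq|m|\leq C_0R\}
\end{equation}
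contains every integer vector within distance $\sqrt n$ of one of the shells $\{|\zeta_Q-t|\leq W\}$. If $m,m'\in\cM$ are parallel and $m'\neq\pm m$, then $|\zeta_Q(m')/\zeta_Q(m)-1|\gg R^{-1}$. Hence
\begin{equation}\label{parallel}
\text{a line through the origin contains at most one pair $\pm m$ from $\Lambda_t$.}
\end{equation}

We give $\cS$ the inner product $\langle A,B\rangle=\tr(AB)$, and write
\begin{equation}
u(x)=\frac{x}{|x|},\qquad v(x)=\trans x\,x\in\cS,\qquad\text{so that } Q(x)=\langle Q,v(x)\rangle .
\end{equation}
Let $\vm=(m_1,\ldots,m_j)\in\cM^j$, and put $u_i=u(m_i)$ and $u(\vm)=(u_1,\ldots,u_j)$. Given $t_1,\ldots,t_j\in[T,2T]$, let $p(\vm)$ be the measure of the set of $Q\in\cC$ with $m_i\in\Lambda_{t_i}$ for all $i$. All our estimates are uniform in the $t_i$. The $i$th condition confines $\langle Q,v(u_i)\rangle$ to an interval of length $O(R^{-n})$, and so
\begin{equation}\label{basic}
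p(\vm)\ll\frac{R^{-nj}}{\|v(u_1)\wedge\cdots\wedge v(u_j)\|}=\prod_{i=1}^j\frac{R^{-n}}{\Delta_i},
\end{equation}
where $\Delta_i$ is the distance from $v(u_i)$ to the span of $v(u_1),\ldots,v(u_{i-1})$. If $\delta_i$ is the distance from $u_i$ to the span of $u_1,\ldots,u_{i-1}$, then
\begin{equation}\label{Deltadelta}
\Delta_i\geq\delta_i .
\end{equation}
To see this when $\delta_i>0$, take the unit vector $z$ orthogonal to $u_1,\ldots,u_{i-1}$ with $z\cdot u_i=\delta_i$. The form $x\mapsto(z\cdot x)(u_i\cdot x)$ has norm at most one, vanishes at $u_1,\ldots,u_{i-1}$, and equals $\delta_i$ at $u_i$.

Call a subspace $F\subset\RR^n$ \emph{admissible} if it is spanned by a subset of $\cM$. Let $D(F)$ be the covolume of $F\cap\ZZ^n$ in $F$, and put $H(F)=R^{\dim F}/D(F)$. Then $D(F)\geq1$ and $H(F)\gg1$. The lattice $F\cap\ZZ^n$ has a fundamental domain of diameter $O(R)$, so it has $O(H(F))$ points in any ball of radius $O(R)$. By a theorem of Schmidt \cite{Schmidt}, there are $O(D^n)$ rational subspaces $F\subset\RR^n$ with $D(F)\leq D$, for any $D\geq1$. Therefore
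\begin{equation}\label{schmidt}
\sum_{F\text{ admissible}}D(F)^{-n}\ll\log R .
\end{equation}

\begin{lem}\label{lemcount}
Let $E\subsetneq F$ be admissible subspaces, $r=\dim E$ and $\delta(m)=\dist(u(m),E)$. Then, for $R^{-1}\leq\tau\leq1$,
\begin{align}
\sum_{m\in(\cM\cap F)\setminus E}\delta(m)^{-1}&\ll H(F)\log R,\label{count1}\\
\sum_{m\in\cM\setminus E,\ \delta(m)\leq\tau}\delta(m)^{-1}&\ll\tau^{n-r-1}R^n\log R.\label{count2}
\end{align}
\end{lem}

\begin{proof}
For $0<\delta\leq1$, let $B$ be the set of $m\in(\cM\cap F)\setminus E$ with $\delta(m)\leq\delta$. Suppose that $B$ is not empty, and let $m_0\in B$ be farthest from $E$. For each integer $l\geq0$, choose $z_l\in3lm_0+(E\cap\ZZ^n)$ whose projection to $E$ has length $O(R)$. The sets $B+z_l\subset F\cap\ZZ^n$ are disjoint, because their projections to $E^\perp$ are. For $l\leq1/\delta$ they lie in a ball of radius $O(R)$. Hence
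\begin{equation}\label{B1}
\#B\ll\delta H(F).
\end{equation}

Now let $F=\RR^n$. If $\delta\geq R^{-1}$, then $B$ lies in a box with $r$ sides $O(R)$ and $n-r$ sides $O(\delta R)$, so $\#B\ll\delta^{n-r}R^n$. If $\delta<R^{-1}$, the sets $B+z_l$ with $l\leq1/(\delta R)$ lie in a box with $r$ sides $O(R)$ and $n-r$ sides $O(1)$, so $\#B\ll\delta R^{r+1}$. In both cases
\begin{equation}\label{B2}
\#B\ll\delta\max(\delta,R^{-1})^{n-r-1}R^n .
\end{equation}
An integer vector outside $E$ has distance at least $1/D(E)$ from $E$. Thus $\delta(m)$ meets only $O(\log R)$ dyadic ranges, and the lemma follows from \eqref{B1} and \eqref{B2}.
\end{proof}

The next bound goes one order beyond the range of Rogers' mean value formula \cite{Rogers}, at the cost of a logarithmic factor.

\begin{prop}\label{propn}
For $t\in[T,2T]$ we have $\int_\cC N_t^n\,dQ\ll(\log R)^{n+1}$.
\end{prop}

\begin{proof}
The integral is the sum of $p(\vm)$ over $\vm\in\cM^n$. Consider the tuples which span a given admissible subspace $F$ of dimension $s$. After reordering, we may assume that $m_1,\ldots,m_s$ is a basis of $F$. By \eqref{basic}, \eqref{Deltadelta} and \eqref{count1}, the sum of $p(m_1,\ldots,m_s)$ over all such bases is $O((R^{-n}H(F)\log R)^s)$. There are $O(H(F)^{n-s})$ choices for the other vectors. The contribution of $F$ is therefore
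\begin{equation*}
\ll R^{-ns}H(F)^n(\log R)^s=D(F)^{-n}(\log R)^s,
\end{equation*}
and we conclude by \eqref{schmidt}.
\end{proof}

\section{Well-conditioned tuples}\label{secGood}

For $\vu=(u_1,\ldots,u_j)\in(\Sph)^j$, define
\begin{equation}
\sigma(\vu)=\min_{a\in\RR^j,\ |a|=1}\Big\|\sum_{i=1}^ja_iv(u_i)\Big\| .
\end{equation}
This is a symmetric Lipschitz function of $\vu$. It does not increase when a vector is appended, and $\Delta_i\geq\sigma(\vu)$ for all $i$. We put
\begin{equation}
\eta=R^{-1/2},
\end{equation}
and call $\vm\in\cM^j$ \emph{good} if $\sigma(u(\vm))\geq\eta$. A single vector is good, and the vectors of a good tuple are pairwise non-parallel.

Let $\omega$ be the uniform probability measure on $(\Sph)^j$. We use the standard fact that a polynomial $P$ which does not vanish identically on $(\Sph)^j$ satisfies
\begin{equation}\label{sublevel}
\omega\{|P|\leq\beta\}\ll_P\beta^{c(P)}\qquad(\beta>0)
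\end{equation}
for some $c(P)>0$. It will only be applied to finitely many polynomials, which depend only on $n$.

\subsection{Comparison with independent points}

\begin{lem}\label{lemcomp}
Let $1\leq j\leq d$ and $t_1,\ldots,t_j\in[T,2T]$.
\begin{enumerate}[{\rm (i)}]
\item There is a constant $C_1$ such that, for every $\cB\subset(\Sph)^j$,
\begin{equation*}
\sum_{\vm\text{ good},\ u(\vm)\in\cB}p(\vm)\ll\omega(\cB^+),
\end{equation*}
where $\cB^+$ is the open $C_1/R$-neighbourhood of $\cB$.
\item Let $w\in C^1(\cS)$ be supported in $\cC$, and let $\phi$ be a bounded Borel function supported in $[-W,W]^j$. Then
\begin{equation*}
\sum_{\vm\text{ good}}\int w(Q)\,\phi\big((\zeta_Q(m_i)-t_i)_{i\leq j}\big)\,dQ=\int w\,(2\rho)^j\,dQ\int_{\RR^j}\phi+O(R^{-c}).
\end{equation*}
\end{enumerate}
\end{lem}

\begin{proof}
Let $\cC'\subset\cP$ be a compact neighbourhood of $\cC$. For $\vx\in(\RR^n)^j$, put
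\begin{equation*}
I(\vx)=\int w(Q)\,\phi\big((\zeta_Q(x_i)-t_i)_{i\leq j}\big)\,dQ,
\end{equation*}
and let $p'(\vx)$ be the measure of the set of $Q\in\cC'$ with $|\zeta_Q(x_i)-t_i|\leq W$ for all $i$. Fubini's theorem and polar coordinates give
\begin{equation}\label{fubini}
\int I(\vx)\,d\vx=\int w\,(2\rho)^j\,dQ\int\phi,\qquad\int_{u(\vx)\in\cB'}p'(\vx)\,d\vx\ll\omega(\cB')
\end{equation}
for every Borel set $\cB'\subset(\Sph)^j$.

Define the linear map $L_\vx:\cS\to\RR^j$ by $L_\vx Q=(R^{-2}Q(x_i))_{i\leq j}$. Suppose that $\vm$ is good and that $\vx$ lies in the cube $\vm+[0,1)^{nj}$. Then $\|L_\vx-L_\vm\|\ll R^{-1}$, and the least singular value of $L_\vm$ is $\gg\eta$. Hence $L_\vx$ has a right inverse $B$ of norm $O(\eta^{-1})$. The endomorphism $M=1+B(L_\vm-L_\vx)$ of $\cS$ satisfies
\begin{equation*}
L_\vx M=L_\vm,\qquad\|M-1\|\ll R^{-1/2}.
\end{equation*}
In particular $M\cC\subset\cC'$ for large $R$, and the substitution $Q\mapsto MQ$ yields
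\begin{equation}\label{compare}
p(\vm)\ll p'(\vx),\qquad I(\vm)=I(\vx)+O\big(R^{-1/2}p'(\vx)\big).
\end{equation}

Integrate \eqref{compare} over the cube and sum over $\vm$. Part (i) then follows from \eqref{fubini}. For part (ii), it remains to bound the integral of $|I(\vx)|$ over the cubes attached to tuples in $\cM^j$ which are not good. On these cubes $\sigma(u(\vx))\leq2\eta$. The Gram determinant of $v(u_1),\ldots,v(u_j)$ is $O(\sigma(\vu)^2)$, and it is not identically zero because the matrices $v(u)$ span $\cS$. By \eqref{sublevel} and \eqref{fubini}, these cubes contribute $O(R^{-c})$.
\end{proof}

\subsection{A quantitative trisecant lemma}

The classical trisecant lemma says that the span of sufficiently few general points of a projective variety contains no further point of the variety; see \cite[Proposition 2.6]{CC}. We need a metric version for the map $v$.

\begin{lem}\label{lemtri}
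For $1\leq j\leq d-n$ there is a polynomial $P_j$, not identically zero on $(\Sph)^j$, such that
\begin{equation}\label{tri}
\sigma(\vu,u)\geq|P_j(\vu)|\,\min_{i\leq j}|u\wedge u_i|\qquad\text{for all }\vu\in(\Sph)^j,\ u\in\Sph .
\end{equation}
In particular, $\sigma(\vu)\gg|P_j(\vu)|$.
\end{lem}

\begin{proof}
We first work over $\CC$, with $v(u)=\trans u\,u$ as before and with Hermitian norms. Write $u\odot z=\trans u\,z+\trans z\,u$. Given unit vectors $u_1,\ldots,u_j\in\CC^n$, let $V$ be the span of the $v(u_i)$. Call $\vu$ \emph{regular} if
\begin{enumerate}[(a)]
\item $\dim V=j$;
\item $v(u)\in V$ only if $u$ is a multiple of some $u_i$;
\item for each $i$, we have $u_i\odot z\in V$ only if $z$ is a multiple of $u_i$.
\end{enumerate}

Regular tuples exist. Take the $d-n$ directions $e_a+e_b$ with $a<b$. They satisfy (a), and $V$ consists of the symmetric matrices $A$ with $A_{aa}=\sum_{b\neq a}A_{ab}$ for all $a$. If $v(y)\in V$ and $S=\sum_by_b$, then $y_a(2y_a-S)=0$ for all $a$. So $y$ is either zero or has exactly two non-zero coordinates, which are equal. This is (b). If $(e_1+e_2)\odot z\in V$, the equations with $a>2$ give $z_a=0$, and the equation with $a=1$ then gives $z_1=z_2$. By symmetry this proves (c). Finally, subtuples of regular tuples are regular.

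We claim that, for $\vu'$ in a neighbourhood of a regular tuple $\vu$ and all unit vectors $u$,
\begin{equation}\label{local}
\sigma(\vu',u)\gg_\vu\min_i|u\wedge u_i'| .
\end{equation}
Otherwise there are $\vu^\nu\to\vu$ and $u^\nu\to u$ such that $\epsilon_\nu=\min_i|u^\nu\wedge u_i^\nu|>0$ and $\sigma(\vu^\nu,u^\nu)=o(\epsilon_\nu)$. By (a), the spans $V_\nu$ of the $v(u_i^\nu)$ converge to $V$, and $\dist(v(u^\nu),V_\nu)=o(\epsilon_\nu)$. By (b), $u$ is parallel to some $u_i$. After rescaling $u^\nu$, we may write $u^\nu=u_i^\nu+z_\nu$ with $z_\nu\perp u_i^\nu$ and $|z_\nu|\asymp\epsilon_\nu\to0$. Then
\begin{equation*}
v(u^\nu)-v(u_i^\nu)=u_i^\nu\odot z_\nu+O(\epsilon_\nu^2).
\end{equation*}
Dividing by $|z_\nu|$ and passing to a subsequence, we obtain a unit vector $z\perp u_i$ with $u_i\odot z\in V$. This contradicts (c) and proves \eqref{local}.

Conditions (a) and (c) are open, so \eqref{local} shows that the regular tuples form a non-empty open subset of $(\mathbb P^{n-1}(\CC))^j$ in the classical topology. This subset is constructible, by Chevalley's theorem. It therefore contains $\{P\neq0\}$ for some non-zero multihomogeneous polynomial $P$. Multiplying $P$ by its conjugate, we may assume that it has real coefficients. It does not vanish identically on $(\Sph)^j$.

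We now return to real vectors. For $0<\beta\leq\max|P|$, let $g(\beta)$ be the infimum of $\sigma(\vu,u)/\min_i|u\wedge u_i|$ over all $\vu$ with $|P(\vu)|\geq\beta$ and all $u\notin\{\pm u_1,\ldots,\pm u_j\}$. By \eqref{local} and compactness, $g(\beta)>0$. The function $g$ is non-decreasing and semi-algebraic. Since semi-algebraic functions of one variable grow at most polynomially \cite[Section 2.6]{BCR}, we have $g(\beta)\geq\kappa\beta^A$ for some $\kappa>0$ and some integer $A\geq1$. Thus \eqref{tri} holds with $P_j=\kappa P^A$. For the last assertion, choose $u$ with $\min_i|u\wedge u_i|\gg1$.
\end{proof}

\section{Truncated correlations}\label{secTrunc}

We first show that a typical pair of shells contains only good tuples.

\begin{lem}\label{lembad}
Let $\Omega$ be the set of $(Q,t,t')\in\cC\times[T,2T]^2$ such that either $|t-t'|\leq2W$, or $\Lambda_t\cup\Lambda_{t'}$ contains a tuple of at most $d-n+1$ vectors, distinct up to sign, which is not good. Then $\Omega$ has measure $O(T^2R^{-c_0})$, where $0<c_0\leq1$ depends only on $n$.
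\end{lem}

\begin{proof}
The condition $|t-t'|\leq2W$ contributes $O(T)$. In the other case, take a shortest tuple $(\vm,m)$ as in the statement. Then $\vm$ is good, and its length $j$ satisfies $1\leq j\leq d-n$. By Lemma \ref{lemtri}, either $|P_j(u(\vm))|\leq\eta^{1/2}$, or $|u(m)\wedge u(m_i)|\leq\eta^{1/2}$ for some $i$.

Fix $t,t'$. The first alternative holds on a set of $Q$ of measure $O(R^{-c})$, by Lemma \ref{lemcomp}(i) with $t_i\in\{t,t'\}$ and by \eqref{sublevel}. The second alternative, with $m$ and $m_i$ not parallel, holds on a set of measure $O(\eta^{(n-2)/2}\log R)$. This follows from \eqref{basic} and \eqref{Deltadelta} for the pair $(m_i,m)$, and from \eqref{count2} with $r=1$.

If $m$ and $m_i$ are parallel, they lie in different shells by \eqref{parallel}. The number of parallel pairs in $\cM^2$ is
\begin{equation*}
\ll\sum_{0<|m_0|\leq C_0R}(R/|m_0|)^2\ll R^n=T .
\end{equation*}
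For fixed $Q$, each such pair confines $(t,t')$ to a set of measure $O(1)$. This case therefore contributes $O(T)$.
\end{proof}

Put $\gamma=c_0/(4K)$, and let $\chi(t)$ be $1$ if $N_t\leq R^\gamma$ and $0$ otherwise. For a bounded Borel function $\phi\geq0$ supported in $[-W,W]^k$, set
\begin{equation}
S_\phi(t)=\sum_{j_1,\ldots,j_k\text{ distinct}}\phi(\zeta_{j_1}-t,\ldots,\zeta_{j_k}-t)=2^{-k}\sum_\vm\phi\big((\zeta_Q(m_i)-t)_{i\leq k}\big).
\end{equation}
The last sum runs over $k$-tuples of non-zero integer vectors which are distinct up to sign.

\begin{prop}\label{proptrunc}
Let $1\leq k\leq K$, let $\phi$ be as above, and let $I\subset[1,2]$ be an interval. For almost every $Q\in\cP$,
\begin{equation}\label{trunc}
\frac1T\int_{TI}S_\phi(t)\chi(t)\,dt\to|I|\,\rho^k\int_{\RR^k}\phi
\end{equation}
as $T\to\infty$ through the powers of $2$.
\end{prop}

\begin{proof}
Denote the two sides of \eqref{trunc} by $Y_T(Q)$ and $Z(Q)$. Let $w\geq0$ be a $C^1$ function with compact support $\cC\subset\cP$. It suffices to prove that
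\begin{equation}\label{variance}
\int w\,(Y_T-Z)^2\,dQ\ll R^{-c},
\end{equation}
since this bound is summable over the powers of $2$ and $w$ is arbitrary.

Suppose that $(Q,t,t')\notin\Omega$. The two shells are then disjoint, and $2k\leq d-n+1$. Hence every pair of tuples which contributes to $S_\phi(t)S_\phi(t')$ forms a good $2k$-tuple. On $\Omega$ we use instead the bound $S_\phi\chi\ll R^{k\gamma}$. Lemma \ref{lemcomp}(ii), applied to $\phi\otimes\phi$, and Lemma \ref{lembad} give
\begin{equation}\label{second}
\int w\,Y_T^2\,dQ\leq\int w\,Z^2\,dQ+O\big(R^{-c}+R^{2k\gamma-c_0}\big).
\end{equation}
Here $2k\gamma-c_0\leq-c_0/2$.

Next we bound the mixed term from below. Put $\beta=R^{-\gamma/(2K+2)}$, and let $\cG$ be the set of $\vm\in\cM^k$ with $|P_k(u(\vm))|\geq\beta$. By Lemma \ref{lemtri}, these tuples satisfy $\sigma(u(\vm))\gg\beta$, so they are good. By Lemma \ref{lemcomp} and \eqref{sublevel},
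\begin{equation}\label{first}
2^{-k}\sum_{\vm\in\cG}\int w\rho^k\,\phi\big((\zeta_Q(m_i)-t)_{i\leq k}\big)\,dQ=\int w\rho^{2k}\,dQ\int\phi+O(R^{-c}).
\end{equation}
We have $1-\chi(t)\leq R^{-\gamma}N_t$. In view of \eqref{parallel}, inserting the factor $\chi(t)$ changes the left hand side of \eqref{first} by
\begin{equation}\label{loss}
\ll R^{-\gamma}\sum_{\vm\in\cG}\Big(p(\vm)+\sum_mp(\vm,m)\Big),
\end{equation}
where $m$ runs over the vectors in $\cM$ which are not parallel to any $m_i$. By \eqref{basic} and \eqref{tri},
\begin{equation*}
p(\vm)\ll R^{-nk}\beta^{-k},\qquad p(\vm,m)\ll R^{-n(k+1)}\beta^{-k-1}\sum_{i=1}^k|u(m)\wedge u(m_i)|^{-1}.
\end{equation*}
Summing over $m$ by \eqref{count2}, with $r=1$ and $\tau=1$, we find that \eqref{loss} is
\begin{equation*}
\ll R^{-\gamma}\beta^{-k-1}\log R\leq R^{-\gamma/2}\log R .
\end{equation*}
Since $\phi\geq0$, integration over $t$ now gives
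\begin{equation*}
\int w\,Y_TZ\,dQ\geq\int w\,Z^2\,dQ-O(R^{-c}).
\end{equation*}
Together with \eqref{second}, this proves \eqref{variance}.
\end{proof}

\section{Cluster estimates}\label{secClusters}

To remove the factor $\chi$ from \eqref{trunc}, we need a moment of $N_t$ of order greater than $k$. For $k\leq n-1$ this is supplied by Proposition \ref{propn}. The purpose of this section is to prove the following substitute for larger $k$.

\begin{prop}\label{propK}
Let $n$ be sufficiently large. For each $t\in[T,2T]$ there is a set $\cE_t\subset\cC$ of measure $O(R^{-n-1})$ such that, for every $\epsilon>0$,
\begin{equation}
\int_{\cC\setminus\cE_t}N_t^{K+1}\,dQ\ll_\epsilon R^\epsilon .
\end{equation}
\end{prop}

Throughout this section $n$ is large and $t$ is fixed. A set of forms of measure $O(R^{-n-1})$ is called \emph{negligible}. Put
\begin{equation}
h=2\lceil n^{2/3}\rceil,\qquad\tau=R^{-1/(20h)} .
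\end{equation}
We call $\vm\in\cM^j$ \emph{spread} if each $u(m_i)$ has distance at least $\tau$ from the span of any $h$ or fewer of $m_1,\ldots,m_{i-1}$. We will show that, outside a negligible set, the spread tuples in $\Lambda_t$ are good, and that a large cluster contains many of them.

\subsection{Long relations}

\begin{lem}\label{lemnet}
Let $1\leq\ell\leq n$, $2\ell+1\leq q\leq d$ and $0<\alpha\leq\beta\leq1$. Let $\cB(\ell,q,\alpha,\beta)$ be the set of $\vu\in(\Sph)^q$ for which there are $u\in\Sph$ and $a_0,\ldots,a_q\in[-1,1]$ such that
\begin{equation}\label{relation}
\Big\|a_0v(u)+\sum_{i=1}^qa_iv(u_i)\Big\|\leq\alpha,
\end{equation}
and such that at least $2\ell+1$ of the numbers $|a_1|,\ldots,|a_q|$ are $\geq\beta$. Then
\begin{equation*}
\omega\big(\cB(\ell,q,\alpha,\beta)\big)\ll\alpha^{-q-n}(\alpha/\beta)^{\ell(\ell+1)/2}.
\end{equation*}
\end{lem}

\begin{proof}
Write $u_i=u(g_i)$, where $g_1,\ldots,g_q$ are independent standard Gaussian vectors in $\RR^n$. The event that $1\leq|g_i|\leq2$ for all $i$ has probability $\gg1$ and is independent of $\vu$, so we may intersect with it. In \eqref{relation}, write $a_iv(u_i)=a_i|g_i|^{-2}v(g_i)$. Round the coefficients away from zero to multiples of $\alpha$, and replace $u$ by a point of an $\alpha$-net of $\Sph$. This produces one of $O(\alpha^{-q-n})$ events of the form
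\begin{equation}\label{event}
\Big\|\sum_{i=1}^qb_iv(g_i)-A\Big\|\ll\alpha,
\end{equation}
with $A$ and the $b_i$ deterministic, and with $|b_i|\geq\beta/4$ for at least $2\ell+1$ indices.

Consider the upper left $\ell\times\ell$ block of $\sum_ib_iv(g_i)$. At a symmetric matrix with eigenvalues $\theta_1,\ldots,\theta_\ell$, its characteristic function has modulus
\begin{equation*}
\prod_{i=1}^q\prod_{r=1}^\ell(1+4b_i^2\theta_r^2)^{-1/4}\leq\prod_{r=1}^\ell(1+\beta^2\theta_r^2/4)^{-(2\ell+1)/4}.
\end{equation*}
In eigenvalue coordinates, Lebesgue measure on symmetric matrices has density proportional to
\begin{equation*}
\prod_{r<s}|\theta_r-\theta_s|\leq\prod_r(1+\theta_r^2)^{(\ell-1)/2}.
\end{equation*}
After rescaling by $\beta/2$, and since $(1+\theta^2)^{-3/4}$ is integrable, we see that the characteristic function has $L^1$ norm $O(\beta^{-\ell(\ell+1)/2})$. The density of the block obeys the same bound. Hence \eqref{event} has probability $O((\alpha/\beta)^{\ell(\ell+1)/2})$.
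\end{proof}

\begin{lem}\label{lemspread}
For $Q$ outside a negligible set, every spread tuple of at most $K+1$ vectors from $\Lambda_t$ is good.
\end{lem}

\begin{proof}
Suppose that such a tuple is not good, and let $(\vm,m)$ be its shortest initial segment which is not good. Then $\vm$ is good, of length $j\leq K$. There is a unit vector $(a_0,\ldots,a_j)$ with
\begin{equation}\label{rel2}
\Big\|a_0v(u(m))+\sum_{i=1}^ja_iv(u(m_i))\Big\|<\eta .
\end{equation}

By \eqref{Deltadelta}, every subtuple of $(\vm,m)$ of length at most $h+1$ has $\prod_i\Delta_i\geq\tau^h$. This product is also the product of the singular values of the map $a\mapsto\sum_i a_iv(u_i)$, and these are $O(1)$. So the subtuple has $\sigma\gg\tau^h=\eta^{1/10}$. It follows that at least $h+1$ of $|a_1|,\ldots,|a_j|$ are $\geq\eta^{1/8}$. Indeed, if not, then deleting the others from \eqref{rel2} would leave such a subtuple with $\sigma\ll\eta^{1/8}$. We distinguish two cases.

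If at least $2n+1$ of $|a_1|,\ldots,|a_j|$ are $\geq\eta^{1/4}$, then the $C_1/R$-neighbourhood of $u(\vm)$ lies in $\cB(n,j,2\eta,\eta^{1/4})$. By Lemma \ref{lemnet}, this set has measure
\begin{equation}\label{exp1}
\ll\eta^{3d/4-K-n}.
\end{equation}

Otherwise, delete from \eqref{rel2} the terms with $i\geq1$ and $|a_i|<\eta^{1/4}$. This leaves a subtuple of $u(\vm)$ of length $q\leq2n$. Its $C_1/R$-neighbourhood lies in $\cB(h/2,q,C\eta^{1/4},\eta^{1/8})$ for a suitable constant $C$. By Lemma \ref{lemnet}, this set has measure
\begin{equation}\label{exp2}
\ll\eta^{h^2/64-3n/4},
\end{equation}
and there are $O(1)$ choices for the positions of the subtuple.

The exponent in \eqref{exp1} is $n^2/8+O(n)$, and the exponent in \eqref{exp2} is at least $n^{4/3}/16-n$. For large $n$ both exceed $2n+2$. Since $\eta^{2n+2}=R^{-n-1}$, Lemma \ref{lemcomp}(i) shows that the set of $Q$ for which $\Lambda_t$ contains such a good tuple $\vm$ is negligible.
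\end{proof}

\subsection{Points near a subspace}

We begin with a deterministic bound for planes, by a simple instance of the determinant method \cite{BP}.

\begin{lem}\label{lemplane}
Let $n>12$. For every $Q\in\cC$ and every admissible plane $F$, we have $\#(\Lambda_t\cap F)\ll_\epsilon R^\epsilon$.
\end{lem}

\begin{proof}
Let $(x,y)\in\ZZ^2$ be the coordinates of $m\in F\cap\ZZ^n$ in a reduced basis, so that $x^2+y^2\ll|m|^2$. The binary form $g(x,y)=t^{-2/n}Q(m)$ satisfies $g(x,y)\gg R^{-2}(x^2+y^2)$. On $\Lambda_t\cap F$ we have $x,y\ll R$ and $g=1+O(R^{-n})$.

By \eqref{parallel}, we may assume that $\Lambda_t\cap F$ contains three pairwise non-parallel points. There is a unique binary quadratic form $f$ which equals $1$ at these points. The linear system for its coefficients has determinant $\pm e$, where $e\ll R^6$ is a positive integer. By Cramer's rule, $ef$ has integer coefficients of size $O(R^4)$, and the coefficients of $f-g$ are $O(R^{4-n})$. Thus $f$ is positive definite. At every point of $\Lambda_t\cap F$, the integer $ef(x,y)-e$ is $O(R^{12-n})$, and hence zero.

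Write $ef=Ax^2+Bxy+Cy^2$. Our points then satisfy
\begin{equation*}
(2Ax+By)^2+(4AC-B^2)y^2=4Ae .
\end{equation*}
They give distinct algebraic integers of norm $4Ae\ll R^{10}$ in an imaginary quadratic field. The number of these is at most six times the number of divisors of $4Ae$.
\end{proof}

\begin{lem}\label{lemflat}
For $Q$ outside a negligible set, the following holds. If $E$ is spanned by at most $h$ vectors from $\Lambda_t$, then
\begin{equation*}
\#\{m\in\Lambda_t:\dist(u(m),E)<\tau\}\ll_\epsilon R^\epsilon .
\end{equation*}
\end{lem}

\begin{proof}
Put $s_0=\lfloor n/3\rfloor-2$, which exceeds $h$ for large $n$. We discard two sets of forms.

The first consists of those $Q$ for which $\Lambda_t$ contains linearly independent vectors $m_1,\ldots,m_{s_0+1}$ with $\delta_i\leq\tau$ for all $i>h$. By \eqref{basic}, \eqref{Deltadelta} and \eqref{count2}, its measure is
\begin{equation*}
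\ll(\log R)^n\prod_{i=h+1}^{s_0+1}\tau^{n-i}\leq(\log R)^nR^{-(s_0-h)n/(40h)}.
\end{equation*}
Since $s_0/h\to\infty$ as $n\to\infty$, this set is negligible for large $n$.

The second consists of those $Q$ for which some admissible subspace $F$, of dimension $s\leq s_0$, contains vectors $m_1,\ldots,m_{s+2}\in\Lambda_t$ such that $v(m_1),\ldots,v(m_{s+2})$ are linearly independent. Fix $F$ and write $H=H(F)$. A reduced basis $b_1,\ldots,b_s$ of $F\cap\ZZ^n$ satisfies
\begin{equation*}
\Big|\sum_ix_ib_i\Big|\asymp\max_i|x_i||b_i|,\qquad\prod_i|b_i|\asymp D(F),\qquad|b_i|\ll R;
\end{equation*}
see \cite{Cassels}. So the matrix $B$ with rows $b_i$ has least singular value $\gg R/H$. The matrices $v(m_i)$ belong to the lattice $\{\trans BXB\}$, where $X$ runs over the integral symmetric $s\times s$ matrices. The non-zero elements of this lattice have norm $\gg(R/H)^2$. By Minkowski's theorem,
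\begin{equation*}
\|v(u(m_1))\wedge\cdots\wedge v(u(m_{s+2}))\|\gg H^{-2(s+2)}.
\end{equation*}
There are $O(H^{s+2})$ such tuples in $F$, and $3(s+2)\leq n$. By \eqref{basic}, the contribution of $F$ is
\begin{equation*}
\ll R^{-n(s+2)}H^{3(s+2)}\ll R^{-n(s+2)}H^n=R^{-2n}D(F)^{-n}.
\end{equation*}
By \eqref{schmidt}, the second set is also negligible.

Now let $Q$ lie outside both sets. Let $A$ be the set of vectors counted in the lemma, and let $s$ be the dimension of its span. Choose a basis of $E$ from $\Lambda_t$, and extend it to a basis $m_1,\ldots,m_s\in A$ of this span. Then $\delta_i<\tau$ for $i>h$, so $s\leq s_0$ by the first exclusion. By the second, the matrices $v(m)$ with $m\in A$ span a space of dimension at most $s+1$.

For $m=\sum_ia_im_i$ we have
\begin{equation*}
v(m)=\sum_ia_i^2\,v(m_i)+\sum_{i<l}a_ia_l\;m_i\odot m_l ,
\end{equation*}
where the matrices $v(m_i)$ and $m_i\odot m_l=\trans m_i\,m_l+\trans m_l\,m_i$ are linearly independent. Hence the vectors $(a_ia_l)_{i<l}$ attached to the elements of $A$ lie on a single line. If such a vector vanishes, $m$ is parallel to some $m_i$. If it does not vanish, its direction determines the support of $(a_i)$; when this support has at least three elements, it also determines $(a_i)$ up to a scalar. Thus $A$ is covered by at most $s+1$ lines and one plane $\RR m_i+\RR m_l$. The lemma follows from \eqref{parallel} and Lemma \ref{lemplane}.
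\end{proof}

\begin{proof}[Proof of Proposition \ref{propK}]
Let $\cE_t$ be the union of the negligible sets in Lemmas \ref{lemspread} and \ref{lemflat}, and let $Q\in\cC\setminus\cE_t$. We build a spread tuple of length $K+1$ in $\Lambda_t$, one vector at a time. At each step the new direction must stay at distance at least $\tau$ from $O(1)$ subspaces. By Lemma \ref{lemflat}, this excludes at most $C_\epsilon R^\epsilon$ vectors. By Lemma \ref{lemspread}, all the resulting tuples are good. Hence $\Lambda_t$ contains at least $\max(N_t-C_\epsilon R^\epsilon,0)^{K+1}$ good tuples of length $K+1$. Since $K+1\leq d$, Lemma \ref{lemcomp}(i) shows that the number of these tuples has integral $O(1)$ over $\cC$. As $\epsilon$ is arbitrary, the proposition follows.
\end{proof}

\section{Correlation functions and gaps}\label{secProofs}

In the two proofs below, $T$ runs through the powers of $2$, the number $W$ is an integer, and $I\subset[1,2]$ is an interval with rational endpoints. For a bounded box $B\subset\RR^{k-1}$ with rational vertices, we use the test function
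\begin{equation}\label{phiB}
\phi(y_1,\ldots,y_k)=1_{[0,1]}(y_1)\,1_B(y_2-y_1,\ldots,y_k-y_1),
\end{equation}
with $W$ large enough that $[-W,W]^k$ contains its support. There are only countably many such choices, so Proposition \ref{proptrunc} holds for all of them outside a single null set.

Let $n_j(B)$ be the number of tuples $(j_2,\ldots,j_k)$ of distinct indices, different from $j$, with $(\zeta_{j_2}-\zeta_j,\ldots,\zeta_{j_k}-\zeta_j)\in B$. Then
\begin{equation}\label{Sbox}
S_\phi(t)=\sum_{j:\ t\leq\zeta_j\leq t+1}n_j(B),\qquad\int\phi=\vol(B).
\end{equation}
For $k=1$ we read $n_j(B)=\vol(B)=1$.

\subsection{Proof of Theorem \ref*{thm1}}

Fix a compact set $\cC\subset\cP$. Let $N_t^+$ be defined like $N_t$, with $W+1$ in place of $W$, so that $N_t\leq N^+_{\lfloor t\rfloor}$. In case (i), apply Proposition \ref{propn} to $N^+_t$ and put $\cE=\emptyset$. In case (ii), apply Proposition \ref{propK} to $N_t^+$ and let $\cE$ be the union of the sets $\cE_t$ over the integers $t\in[T,2T]$. In both cases $\cE$ has measure $O(TR^{-n-1})=O(R^{-1})$, and
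\begin{equation*}
\int_{\cC\setminus\cE}\frac1T\int_T^{2T}S_\phi(t)(1-\chi(t))\,dt\,dQ\ll R^{-\gamma}\sup_t\int_{\cC\setminus\cE}N_t^{k+1}\,dQ\ll R^{-\gamma/2}.
\end{equation*}
Both bounds are summable over $T$. By the Borel--Cantelli lemma, \eqref{trunc} remains true without the factor $\chi$, for almost every $Q$.

Summing over dyadic blocks and using $S_\phi\geq0$, we obtain
\begin{equation*}
\lim_{X\to\infty}\frac1X\int_0^XS_\phi(t)\,dt=\rho^k\vol(B).
\end{equation*}
By \eqref{Sbox}, the integral lies between $\sum_{1\leq\zeta_j\leq X}n_j(B)$ and $\sum_{\zeta_j\leq X+1}n_j(B)$. Therefore
\begin{equation*}
\lim_{X\to\infty}\frac1X\sum_{\zeta_j\leq X}n_j(B)=\rho^k\vol(B).
\end{equation*}
Every function in $C_c(\RR^{k-1})$ is a uniform limit of linear combinations of indicator functions of rational boxes, all contained in one fixed box. So the corresponding limit holds for continuous test functions. The substitution $\xi_j=\rho\zeta_j$ gives \eqref{poisson}.\qed

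\subsection{Proof of Theorem \ref*{thm2}}

We use inclusion-exclusion as in \cite{KR}, with weights which record the truncation. Fix a rational $y>0$ and an integer $W\geq y+1$. Put $\lambda=\rho y$ and
\begin{equation*}
r_j=\#\{i:0<\zeta_i-\zeta_j\leq y\},\qquad\theta_j=\int_{TI\cap[\zeta_j-1,\zeta_j]}\chi(t)\,dt\in[0,1].
\end{equation*}
For $B=(0,y]^l$ we have $n_j(B)=l!\binom{r_j}{l}$. Hence, for almost every $Q$, Proposition \ref{proptrunc} and \eqref{Sbox} give
\begin{equation}\label{binom}
\frac{1}{\rho T|I|}\sum_j\theta_j\binom{r_j}{l}\to\frac{\lambda^l}{l!}\qquad(0\leq l\leq K-1).
\end{equation}

By the Bonferroni inequalities, the indicator of the condition $r_j=0$ lies between the sums $\sum_{l\leq L}(-1)^l\binom{r_j}{l}$ for $L=K-2$ and $L=K-1$, the even $L$ giving the upper bound. In the same way, $\e^{-\lambda}$ lies between the corresponding partial sums of its Taylor series, which differ by $\lambda^{K-1}/(K-1)!$. Thus
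\begin{equation}\label{weighted}
\limsup_{T\to\infty}\bigg|\frac1{\rho T|I|}\sum_{j:\ r_j=0}\theta_j-\e^{-\lambda}\bigg|\leq\frac{\lambda^{K-1}}{(K-1)!}.
\end{equation}

The weight $\theta_j$ vanishes unless $\zeta_j\in TI+[0,1]$. By Weyl's law there are $\rho T|I|+o(T)$ such indices. The case $l=0$ of \eqref{binom} shows that the sum of $1-\theta_j$ over them is $o(T)$. We may therefore replace $\theta_j$ in \eqref{weighted} by the indicator of the condition $\zeta_j\in TI$.

For almost every $Q$ the $\zeta_j$ are distinct, and then $r_j=0$ is equivalent to $\xi_{j+1}-\xi_j>\lambda$. Summing over dyadic blocks proves \eqref{gaps} for the dense set of values $\lambda=\rho y$. The general case follows by monotonicity in $\lambda$.\qed

\subsection{Divergence of the mean}\label{secDiv}

Finally we justify Remark \ref{remdiv}. Let $n\geq5$, let $\cU\subset\cP$ be open and non-empty, and let $f\geq0$ with $f(0)>0$. Choose a rational form $Q_0\in\cU$ and a small constant $\kappa>0$. Consider the forms $Q$ in a small fixed neighbourhood of $Q_0$ whose upper left $5\times5$ block is within $\kappa/X$ of that of $Q_0$. These have measure $\gg X^{-15}$.

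There are $\gg X^{5/n}$ vectors $m\in\ZZ^5\times\{0\}$ with $|m|\leq\kappa X^{1/n}$, and $Q_0$ takes only $O(X^{2/n})$ values on them. By convexity, there are $\gg X^{(3k+2)/n}$ tuples of $k$ such vectors, distinct up to sign, on which $Q_0$ is constant. For the forms $Q$ above, the unfolded eigenvalues in such a tuple are at most $X$ and differ by $O(\kappa)$. Hence
\begin{equation*}
\int_\cU\cR_k(f,X)\,dQ\gg X^{(3k+2)/n-16},
\end{equation*}
which tends to infinity when $k\geq16n/3$.

\end{document}
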